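# Componentwise Accurate Matrix Multiplication in Subcubic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Fast matrix multiplication algorithms satisfy weaker error bounds than the classical algorithm. Miller showed in 1975 that this is unavoidable for straight-line programs, which need $n^3$ multiplications to attain the componentwise bound. We show that an algorithm that may compare exponents attains this bound in truly subcubic time. For $n\times n$ matrices with $p$-bit significands and $u=2^{-p}$, we compute $\hat C$ with $|\hat C-AB|\le 2u|A||B|$ in expected time $\tilde O(p\,n^{2.9977})$, for any range of exponents. The product is split into thin fixed-point products, each scaled so that its rank-one error bound lies below the error allowed in every entry that uses it. Only those entries are evaluated, using the recent algorithm of Alman and Vassilevska Williams. When significands and exponents have $O(\log n)$ bits, we compute the correctly rounded product in expected time $\tilde O(n^{2.9965})$, with high probability and under arbitrary cancellation. As applications, we obtain subcubic Gaussian elimination with the componentwise backward error bound, subcubic entrywise inversion of diagonally dominant M-matrices, and subquadratic correctly rounded convolution. The results are asymptotic, and the algorithms are not practical.

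## 1 Introduction and Related Work

Two kinds of algorithms are used to accelerate floating-point matrix multiplication (GEMM), and both give up some accuracy. Following [12], we measure the loss by the grades in Table 1. The classical algorithm earns an A.

**Table 1.** Grades of a computed product $\hat C\approx C=AB$. The functions $f_A,f_B,f_C$ grow at most polynomially.

| Grade | Error bound |
|---|---|
| A | $\lvert\hat c_{ij}-c_{ij}\rvert\le f_A(n)\,u\sum_k\lvert a_{ik}b_{kj}\rvert$ |
| B | $\lvert\hat c_{ij}-c_{ij}\rvert\le f_B(n)\,u\,\max_k\lvert a_{ik}\rvert\,\max_k\lvert b_{kj}\rvert$ |
| C | $\lVert\hat C-C\rVert\le f_C(n)\,u\,\lVert A\rVert\,\lVert B\rVert$ |

The first kind consists of Strassen-like algorithms. They earn a C [11], which diagonal scaling raises to a B [13, 2]. Miller [22] proved that a straight-line program of additions, subtractions and multiplications cannot earn an A with fewer than $n^3$ multiplications. His theorem is usually read as a general trade-off between speed and componentwise accuracy [17, Ch. 23], [12]. The trade-off also appears in applications. Chen et al. [9] invert diagonally dominant M-matrices to entrywise accuracy in cubic time, and explain why fast multiplication does not help.

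The second kind converts the inputs to fixed point and multiplies them exactly, as in the Ozaki schemes [23, 24]. With a fixed number of slices this earns a B. The grade can be raised by adapting the number of slices to the data [26, 4], but that number grows with the spread of the exponents. If the exponents are bounded by $\Lambda$, the exact product costs $\tilde O((p+\Lambda)n^{\omega+\eta})$, where $\omega$ is the exponent of matrix multiplication and $\eta>0$ is arbitrary. This is subcubic for any one fixed format as $n\to\infty$. It is no help once $\Lambda\ge n$, which already occurs for random walks on unweighted graphs [9]. It also gives no bound in the standard model of error analysis, where exponents are unrestricted. Whether any algorithm can earn an A in time $O(n^{3-\delta})$ in that model, for a constant $\delta>0$, has to our knowledge remained open.

Our starting point is the work of Kulkarni, Demmel and Grigori [19]. They show that Cholesky factorization loses nothing from a grade B GEMM. The grade B bound has rank one, and positive definiteness places it below the error that the factorization is allowed anyway. They then track this bound to select the precision of each update. A general product has no such structure, so we create it. We divide the terms among many fixed-point products and scale each product until its rank-one bound is harmless.

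Each of these products is needed at only a few positions. Alman and Vassilevska Williams [1] recently showed that selected entries of a thin integer product can be computed in less time than it takes to write the product down. They deduced truly subcubic algorithms for the $(\min,+)$ product and all-pairs shortest paths (APSP). Simplifications, improved bounds and derandomizations followed [18, 20, 25, 6, 14]. Some result of this kind is necessary for us, because a grade A GEMM computes $(\min,+)$ products (Section 6.4).

The closest earlier work is that of Chan, Vassilevska Williams and Xu [7, 8]. They combine Fredman's trick [15] with Matoušek's dominance product [21] to find and count the terms that attain a minimum or pass a threshold. We use their method to locate the largest term of a dot product. Our problem differs in that we must then add signed terms of all magnitudes, at a cost nearly linear in the number of correct bits. For correct rounding we must also find the leading bit of the sum, which may lie far below its largest term.

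## 2 Contributions

- We give a grade A GEMM with $f_A(n)=2$ that runs in expected time $\tilde O(p\,n^{2.9977})$ for arbitrary exponents (Theorem 4.1). The error bound always holds, and only the running time is random. The algorithm branches on comparisons, so Miller's theorem does not apply to it. The new step is Lemma 4.4, which uses the separators of a dominance computation as scale factors.
- For formats with $O(\log n)$ bits, we compute the correctly rounded product in expected time $\tilde O(n^{2.9965})$ with high probability (Theorem 5.1). This is the grade called A++ in [12].
- We obtain subcubic LU factorization and triangular solves with componentwise residual bounds. We improve the $\tilde O(n^3(L+\log\frac1\epsilon))$ bit complexity of [9] for entrywise M-matrix inversion by a polynomial factor in $n$. We also obtain subquadratic correctly rounded convolution.

Section 3 fixes the model and states the external algorithm on which we rely. Section 4 constructs the grade A product and Section 5 the correctly rounded one. Section 6 contains the applications.

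## 3 Background

Absolute values of matrices and inequalities between them are entrywise. The bracket $[\cdot]$ equals 1 if the condition inside holds and 0 otherwise. Unless stated otherwise, $A$ is $n\times m$ and $B$ is $m\times n$ with $m\ge n$, and $C=AB$. We call $a_{ik}b_{kj}$ the $k$-th *term* of $c_{ij}$, and put
$$\nu_{ij}=\max_k|a_{ik}b_{kj}|.$$
The notation $\tilde O$ hides factors that are polylogarithmic in the dimensions and the precision.

### 3.1 Floating-Point Model

For $p\ge2$, the set $\mathbb F_p$ consists of zero and the numbers $\bar a\,2^e$ with $e\in\mathbb Z$, $\frac12\le|\bar a|<1$ and $2^p\bar a\in\mathbb Z$. There is no overflow or underflow, and rounding to nearest has relative error at most $u=2^{-p}$.

Time is measured on a random access machine with words of $O(\log(mp))$ bits. In Section 4 the exponents may be arbitrarily large. They are only added, subtracted and compared, with each other or with word-size integers, and each such operation counts as one step. A difference of exponents is needed as a shift count only when it is $O(p+\log m)$, and a binary search then converts it to a word.

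Write $a_{ik}=\bar a_{ik}2^{e_{ik}}$ and $b_{kj}=\bar b_{kj}2^{f_{kj}}$, and let $\Lambda$ bound the magnitudes of the exponents of the nonzero entries. A zero entry is given significand 0 and exponent $-3\Lambda-1$. The *score* of the $k$-th term of $c_{ij}$ is
$$s_k=s_k(i,j)=e_{ik}+f_{kj}.$$
Every zero term has a lower score than every nonzero term, and a nonzero term satisfies
$$\tfrac14\,2^{s_k}\le|a_{ik}b_{kj}|<2^{s_k}.\tag{1}$$

### 3.2 Selected Entries of Thin Products

**Theorem 3.1** ([1, Theorem 1]). *Let $N\ge D^{18}$, and let $X\in\mathbb Z^{N\times D}$ and $Y\in\mathbb Z^{D\times N}$ have entries of magnitude $N^{O(1)}$. For any set $W$ of at most $N^2/\sqrt D$ positions, the entries of $XY$ in $W$ can be computed deterministically with $O(N^2/D^{0.063})$ operations on $O(\log N)$-bit integers.*

We set
$$\alpha=\tfrac1{18},\qquad\sigma=0.063,\qquad D=\lfloor n^\alpha\rfloor,\qquad\delta_1=\tfrac23\alpha\sigma=\tfrac7{3000},\qquad\delta_2=\alpha\sigma=0.0035.$$
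Our proofs work for any $0<\alpha,\sigma\le\frac12$ such that the theorem holds for $D\le N^\alpha$ in time $\tilde O(N^2/D^\sigma)$. Improvements of these two constants therefore carry over. A product with inner dimension less than $D$ is padded with zeros.

**Lemma 3.2.** *If $X\in\mathbb Z^{n\times D}$ and $Y\in\mathbb Z^{D\times n}$ have entries of $O(P)$ bits, then the entries of $XY$ in any set $W$ can be computed in time*
$$\tilde O\big(P\,(n^2D^{-\sigma}+|W|D^{1/2-\sigma})\big).$$

*Proof.* Split $W$ into $O(1+|W|\sqrt D/n^2)$ sets of the size allowed in Theorem 3.1. As in Ozaki 2 [24], the product is determined by its residues modulo the first $O(P+\log D)$ primes. Each residue has $\tilde O(1)$ bits, so after cutting the residues into bits we need $\tilde O(1)$ calls of Theorem 3.1 per prime and per set. Fast modular reduction and Chinese remaindering cost $\tilde O(P)$ for each of the $2nD\le2n^2D^{-\sigma}$ inputs and $|W|$ outputs. ∎

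### 3.3 Fixed-Point Emulation

Let $\operatorname{tr}(x)$ denote $x$ truncated toward zero to a multiple of $2^{-P}$, applied entrywise to matrices. The next lemma is the grade B bound for rows and columns of magnitude at most 1.

**Lemma 3.3.** *Let $X\in\mathbb R^{n\times D}$ and $Y\in\mathbb R^{D\times n}$ have entries in $[-1,1]$. Then*
$$|\operatorname{tr}(X)\operatorname{tr}(Y)-XY|_{ij}\le2^{1-P}\,\#\{l:X[i,l]\,Y[l,j]\ne0\}.$$
*Selected entries of $\operatorname{tr}(X)\operatorname{tr}(Y)$ can be computed exactly in the time given in Lemma 3.2.*

*Proof.* For $|x|,|y|\le1$ we have $|\operatorname{tr}(x)\operatorname{tr}(y)-xy|\le2\cdot2^{-P}$, and the difference is zero if $xy=0$. The matrices $2^P\operatorname{tr}(X)$ and $2^P\operatorname{tr}(Y)$ have integer entries. ∎

## 4 Grade A Multiplication

**Theorem 4.1.** *For $A\in\mathbb F_p^{n\times m}$ and $B\in\mathbb F_p^{m\times n}$, Algorithm 1 returns $\hat C\in\mathbb F_p^{n\times n}$ with*
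$$|\hat c_{ij}-c_{ij}|\le u\,(|c_{ij}|+\nu_{ij})\le2u\,(|A||B|)_{ij}.\tag{2}$$
*Its expected time is $\tilde O(p\,m\,n^{2-\delta_1})$, which includes $\tilde O(m\,n^{2-\delta_1})$ operations on exponents.*

We use the parameters
$$d=\lfloor D^{1/2-\sigma/3}\rfloor,\qquad g=\lfloor D/d\rfloor,\qquad P=p+\lceil\log_2(48m)\rceil,\qquad\Phi=n^2D^{1/2-\sigma}.$$
They satisfy
$$dg\le D,\qquad d\le\sqrt D,\qquad d^2n^2/g=O(d^3n^2/D)=O(\Phi).\tag{3}$$
Pad the inner dimension with zeros to a multiple of $d$, which is at most $2m$, and divide it into blocks of $d$ indices. In Sections 4.1–4.3 we fix one block $K$ and number its indices $0,\dots,d-1$. Our aim is to process it in time $\tilde O(P\Phi)$, compared with $\tilde O(p\,dn^2)$ for the classical algorithm. Sections 4.1 and 4.2 adapt the reduction of [7], which [1] uses for real APSP.

### 4.1 Grouping the Rows and Columns

We say that $k$ *beats* $h$ at $(i,j)$ if $s_k>s_h$, or if $s_k=s_h$ and $k>h$. For each $(i,j)$ this is a strict total order on $K$. We call its greatest element the *pivot* of $(i,j)$.

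For each $h,k\in K$, give row $i$ and column $j$ the keys
$$\rho_{hk}(i)=e_{ik}-e_{ih},\qquad\chi_{hk}(j)=f_{hj}-f_{kj},$$
so that
$$s_k-s_h=\rho_{hk}(i)-\chi_{hk}(j).\tag{4}$$
Sort the $n$ rows and $n$ columns into one list by increasing key. Among equal keys, put columns first if $k>h$ and rows first if $k\le h$. By (4),
$$k\text{ beats }h\text{ at }(i,j)\iff\text{row }i\text{ follows column }j\text{ in list }(h,k).\tag{5}$$

Cut each list into $g$ nonempty consecutive groups of at most $\lceil2n/g\rceil$ items. Let $r_{hk}(i)$ and $r'_{hk}(j)$ be the numbers of the groups that contain row $i$ and column $j$. Let the *separator* $\tau_{hk}(r)$ be the largest key in group $r$. Building all the lists takes time $\tilde O(d^2n)=\tilde O(\Phi)$.

Suppose that an index $h(i,j)\in K$ is assigned to every position, and let $W_h=\{(i,j):h(i,j)=h\}$. We call $(i,j,k)$ *exceptional* if $r_{hk}(i)=r'_{hk}(j)$ for $h=h(i,j)$. Each of the $d^2$ lists has $O(n^2/g)$ row–column pairs that share a group. By (3), there are $O(\Phi)$ exceptional triples, and we can list them in time $O(\Phi)$ by scanning these pairs.

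We will repeatedly compute one thin product on each set $W_h$. For entries of $O(P)$ bits, Lemma 3.2 and (3) bound the total time by
$$\sum_{h\in K}\tilde O\big(P\,(n^2D^{-\sigma}+|W_h|D^{1/2-\sigma})\big)=\tilde O(P\Phi).\tag{6}$$

**Lemma 4.2.** *Given any assignment $h(i,j)$ and weights $w_k\in\{0,\dots,d\}$, the sums*
$$\sum_{k\in K}w_k\,[\,k\text{ beats }h(i,j)\text{ at }(i,j)\,]$$
*can be computed for all $(i,j)$ in time $\tilde O(\Phi)$.*

*Proof.* For each $h$, index the inner dimension by the $dg\le D$ pairs $(k,r)$, and set
$$X[i,(k,r)]=w_k\,[r_{hk}(i)=r],\qquad Y[(k,r),j]=[r'_{hk}(j)<r].$$
For $(i,j)\in W_h$, (5) shows that $(XY)_{ij}$ is the contribution of the indices $k$ that are not exceptional. These entries cost $\tilde O(\Phi)$ in total, by (6) with $O(\log n)$ in place of $P$. We add the exceptional triples one at a time. ∎

### 4.2 Finding the Pivots

**Lemma 4.3.** *The pivots of all $n^2$ positions can be found in expected time $\tilde O(\Phi)$.*

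*Proof.* Start from any assignment, and put $J=\lceil\log_2d\rceil$. In each round, draw $l$ uniformly from $\{0,\dots,J\}$, and form $S\subseteq K$ by including each index independently with probability $2^{-l}$. Apply Lemma 4.2 with the weights $[k\in S]$ and $k\,[k\in S]$. Wherever the first sum equals 1, the second sum is an index that beats $h(i,j)$, and we replace $h(i,j)$ by it. A third call, with all weights equal to 1, tells us whether every $h(i,j)$ is now the pivot. If so, we stop.

Fix a position at which $z\ge1$ indices beat $h(i,j)$. With probability $1/(J+1)$ we draw $l=\lceil\log_2z\rceil$. In that case $S$ contains exactly one of these indices with probability
$$z2^{-l}(1-2^{-l})^{z-1}\ge\tfrac12(1-1/z)^{z-1}\ge\tfrac16.$$
By symmetry this index is uniform among the $z$ candidates, so the new value of $z$ has conditional mean $(z-1)/2$. Since $z$ never increases, each round multiplies its expectation by at most $1-\frac1{12(J+1)}$.

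The sum of $z$ over all positions is initially at most $dn^2$. The probability of needing more than $t$ rounds is therefore at most $dn^2\exp\big(-\frac t{12(J+1)}\big)$, and the expected number of rounds is $O(\log^2n)$. ∎

### 4.3 Scaling by the Separators

From now on $h(i,j)$ is the pivot. Suppose we divide row $i$ of $A$ by $2^{e_{ih}}$ and column $j$ of $B$ by $2^{f_{hj}}$. For $(i,j)\in W_h$, all terms in the block then have magnitude less than 1. Their two factors can still be huge and tiny, so a grade B bound says nothing yet. No single scaling of inner index $k$ repairs this for all rows and columns. We therefore make $g$ copies of $k$ and scale copy $r$ by the separator $\tau_{hk}(r)$:
$$
\begin{aligned}
X_h[i,(k,r)]&=[r_{hk}(i)=r]\;\bar a_{ik}\,2^{\rho_{hk}(i)-\tau_{hk}(r)},\\
Y_h[(k,r),j]&=[r'_{hk}(j)>r]\;\bar b_{kj}\,2^{\tau_{hk}(r)-\chi_{hk}(j)}.
\end{aligned}\tag{7}
$$

**Lemma 4.4.** *All entries of $X_h$ and $Y_h$ lie in $[-1,1]$. For $(i,j)\in W_h$,*
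$$(X_hY_h)_{ij}=2^{-s_h}\sum_{\substack{k\in K\\(i,j,k)\text{ not exceptional}}}a_{ik}b_{kj}.\tag{8}$$
*Each index $k$ in this sum gives at most one nonzero product in $(X_hY_h)_{ij}$, and the other indices give none.*

*Proof.* A row in group $r$ has key at most $\tau_{hk}(r)$, and a column in a later group has key at least $\tau_{hk}(r)$. So the powers of two in the nonzero entries of (7) are at most 1.

Fix $i,j,k$. The product $X_h[i,(k,r)]\,Y_h[(k,r),j]$ vanishes unless $r=r_{hk}(i)<r'_{hk}(j)$. In that case the separator cancels, and by (4) the product equals
$$\bar a_{ik}\bar b_{kj}\,2^{s_k-s_h}=2^{-s_h}a_{ik}b_{kj}.$$
For $(i,j)\in W_h$ no index beats $h$, so (5) gives $r_{hk}(i)\le r'_{hk}(j)$ for every $k$. Equality holds exactly when $(i,j,k)$ is exceptional. ∎

Thus the grade B error of $X_hY_h$ is a small multiple of $2^{s_h}$ in the original units, and $2^{s_h}$ is comparable to the largest term in the block.

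### 4.4 The Algorithm and Its Error Analysis

**Algorithm 1: Grade A GEMM from thin fixed-point products**

*Input:* $A\in\mathbb F_p^{n\times m}$ and $B\in\mathbb F_p^{m\times n}$. *Output:* $\hat C$ satisfying (2).

1. For each block $K$:
   1. Build the lists and groups of Section 4.1.
   2. Find the pivots by Lemma 4.3. Let $s^{(K)}_{ij}$ be the score of the pivot of $(i,j)$.
   3. For each $h\in K$ and $(i,j)\in W_h$, compute $v^{(K)}_{ij}=(\operatorname{tr}(X_h)\operatorname{tr}(Y_h))_{ij}$ by Lemma 3.3.
   4. For each exceptional $(i,j,k)$, add $\operatorname{tr}\big(2^{-s^{(K)}_{ij}}a_{ik}b_{kj}\big)$ to $v^{(K)}_{ij}$.
2. For each $(i,j)$, let $s^*_{ij}=\max_Ks^{(K)}_{ij}$ and form exactly
$$\tilde c_{ij}=2^{s^*_{ij}}\sum_K\operatorname{tr}\big(2^{s^{(K)}_{ij}-s^*_{ij}}\,v^{(K)}_{ij}\big).$$
3. Round $\tilde c_{ij}$ to the nearest $\hat c_{ij}\in\mathbb F_p$.

*Proof of Theorem 4.1.* Fix $(i,j)$ and drop these subscripts from $v$, $s$, $c$ and $\nu$. If $\nu=0$, every truncated product has a zero factor, and $\hat c=c=0$.

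Suppose $\nu>0$. By Lemmas 3.3 and 4.4, each index $k\in K$ contributes an error of at most $2^{1-P}$ to $v^{(K)}$, whether or not it is exceptional. Hence
$$\Big|2^{s^{(K)}}v^{(K)}-\sum_{k\in K}a_{ik}b_{kj}\Big|\le2d\,2^{-P}2^{s^{(K)}}.$$
Step 2 adds an error of at most $2^{-P}2^{s^*}$ per block, and there are at most $2m/d$ blocks. The largest score $s^*$ belongs to a nonzero term, so $2^{s^*}\le4\nu$ by (1). Therefore
$$|\tilde c-c|\le\frac{2m}d\,(2d+1)\,2^{-P}2^{s^*}\le24m\,2^{-P}\nu\le\frac u2\,\nu.$$
The final rounding adds at most $u|\tilde c|\le u|c|+u^2\nu/2$. This proves (2).

For the running time, note that the significands and fixed-point numbers all have $O(P)$ bits, and that $P=\tilde O(p)$. For each block, Steps 1.1 and 1.2 take expected time $\tilde O(\Phi)$. Step 1.3 takes $\tilde O(P\Phi)$ by (6), and this also covers forming the $2dnD$ entries of the matrices (7). Step 1.4 handles $O(\Phi)$ triples, and Step 2 handles $n^2\le\Phi$ numbers per block. Only $\tilde O(\Phi)$ operations per block involve exponents. Summing over the blocks, and using
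$$\frac md\,\Phi=O(mn^2D^{-2\sigma/3})=O(mn^{2-\delta_1}),$$
gives both bounds. ∎

Only Lemma 4.3 is randomized. Suppose a deterministic algorithm forms real $N\times N$ $(\max,+)$ products in time $O(N^{3-\delta_0})$, using only additions, subtractions and comparisons of its inputs (see [6, 14]). Apply it to the $d\times d$ tiles of $(d\,e_{ik}+k)$ and $(d\,f_{kj})$, and carry along the residue modulo $d$ of each value. The residues of the outputs are the pivots, found in time $\tilde O(n^2d^{1-\delta_0})$ per block. Theorem 4.1 then holds deterministically with a possibly smaller positive constant in place of $\delta_1$. We do not use this observation below.

## 5 Correctly Rounded Multiplication

The bound (2) gives no correct digits of $c_{ij}$ when its large terms cancel. In this section we remove that limitation for formats that fit in $O(1)$ words.

**Theorem 5.1.** *Suppose that $p=O(\log n)$ and $m,\Lambda\le n^{O(1)}$. There is a randomized algorithm with expected time $\tilde O(m\,n^{2-\delta_2})$ that, with probability at least $1-1/n$, returns every entry of $AB$ correctly rounded to $\mathbb F_p$. The rounding may be to nearest or directed.*

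We assume that $n$ exceeds a suitable constant, since otherwise the sums can be formed exactly. The idea is to choose, separately for each entry, how many of the leading terms must be kept.

### 5.1 Sums Above a Threshold

In the next two lemmas, $e_{ik},x_{ik},f_{kj},y_{kj}$ and $t_{ij}$ are arbitrary integers of magnitude $n^{O(1)}$. The first lemma is a weighted form of Exact Triangle counting, and uses hashing modulo a prime as in [1]. Reductions that keep the full saving of the thin product were given for the unweighted problems in [20]. We detect hash collisions by a sum of squares, as is done in pattern matching [10].

**Lemma 5.2.** *The sums $\sum_k[e_{ik}+f_{kj}=t_{ij}]\,x_{ik}y_{kj}$ can be computed exactly for all $(i,j)$ in expected time $\tilde O(m\,n^{2-\delta_2})$.*

*Proof.* Put $\Delta_k=e_{ik}+f_{kj}-t_{ij}$, and draw $q$ uniformly from the primes up to $\sqrt D$. There are $\Omega(\sqrt D/\log n)$ such primes, and a nonzero $\Delta_k$ has $O(\log n)$ prime factors. We can therefore choose a block size $d'=\Theta(\sqrt D/\log^2n)$ with the following property. For any position $(i,j)$ and any block $K$ of at most $d'$ indices, the probability that $q$ divides some nonzero $\Delta_k$ with $k\in K$ is at most $\frac12$.

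Fix $K$ and $q$. For each residue $z$ modulo $q$, define
$$X[i,(k,r)]=x_{ik}\,[e_{ik}\equiv r],\qquad Y_z[(k,r),j]=y_{kj}\,[f_{kj}\equiv z-r],$$
where $k\in K$ and $r$ ranges over the residues. The inner dimension is at most $d'q\le D$. At the positions with $t_{ij}\equiv z$,
$$(XY_z)_{ij}=\sum_{k\in K}[\,q\mid\Delta_k\,]\,x_{ik}y_{kj}.\tag{9}$$
These sets of positions partition all $n^2$ positions. By Lemma 3.2, the sums (9) cost $\tilde O(qn^2D^{-\sigma}+\Phi)=\tilde O(\Phi)$ in total.

Evaluate (9) six more times, with $x_{ik}y_{kj}$ replaced by $e_{ik}^2$, $e_{ik}f_{kj}$, $f_{kj}^2$, $e_{ik}$, $f_{kj}$ and $1$. Combining the results with $t_{ij}$ gives $\sum_{k\in K}[q\mid\Delta_k]\,\Delta_k^2$. This vanishes exactly when $q$ divides no nonzero $\Delta_k$ in the block. In that case (9) is the desired block sum, and we accept it.

Repeat with independent primes until every position has been accepted. The expected number of repetitions is $O(\log n)$. The total over all blocks is $\tilde O(\Phi\,m/\sqrt D)=\tilde O(mn^2D^{-\sigma})$. ∎

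Inequalities reduce to equalities one bit at a time, as in [28].

**Lemma 5.3.** *The sums $\sum_k[e_{ik}+f_{kj}\ge t_{ij}]\,x_{ik}y_{kj}$ can be computed exactly for all $(i,j)$ in expected time $\tilde O(m\,n^{2-\delta_2})$.*

*Proof.* After a shift we may assume that all $e_{ik}$ and $f_{kj}$ are nonnegative. Write $e=2e'+e_0$ and $f=2f'+f_0$ with $e_0,f_0\in\{0,1\}$, and let $t'=\lceil t/2\rceil$. Then
$$[e+f\ge t]=[e'+f'\ge t']+[e'+f'=t'-1]\,[e_0+f_0\ge t-2t'+2].$$
The last summand is handled by four calls of Lemma 5.2, one for each value of $(e_0,f_0)$, with the weights of the other parities set to zero. Each position adds the results that its own $t$ requires. We recurse on the first summand. After $O(\log n)$ halvings all $e$ and $f$ are zero, and the remaining sum is $[t_{ij}\le0]\sum_kx_{ik}y_{kj}$. One more call of Lemma 5.2 computes it. ∎

### 5.2 Locating the Leading Bits

**Lemma 5.4.** *Under the assumptions of Theorem 5.1, let $1\le b=O(\log n)$. In expected time $\tilde O(m\,n^{2-\delta_2})$ we can compute numbers $\tilde c_{ij}$, with significands and exponents of $O(\log n)$ bits, such that with probability at least $1-n^{-2}$,*
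$$|\tilde c_{ij}-c_{ij}|\le2^{-b}|c_{ij}|\qquad\text{for all }i,j.$$

*Proof.* Fix a position, and for $t\in\mathbb Z$ define the integer
$$S(t)=2^{2p}\sum_{k:\,s_k\ge t}\bar a_{ik}\bar b_{kj}\,2^{s_k-t}.$$
Put $R=m2^{2p}$ and $M=2^{b+1}R$, which are both $n^{O(1)}$. Bounding the omitted terms, and the terms of score $t-1$, gives
$$|2^{2p-t}c_{ij}-S(t)|\le R/2,\qquad|S(t-1)-2S(t)|\le R.\tag{10}$$
Call $t$ *small* if $|S(t)|\le M$. Suppose for now that we can test whether $t$ is small, and obtain $S(t)$ when it is.

Let all scores lie in $[-\Lambda',\Lambda']$, where $\Lambda'=n^{O(1)}$. If $t=-\Lambda'$ is small, then $2^{t-2p}S(t)=c_{ij}$ exactly. Otherwise, note that $\Lambda'+1$ is small because $S(\Lambda'+1)=0$. Bisection keeps an upper endpoint that is small and a lower endpoint that is not, and it needs no monotonicity. After $O(\log n)$ tests it finds $t$ with $|S(t)|\le M<|S(t-1)|$. By (10),
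$$|2^{2p-t}c_{ij}|\ge|S(t)|-\frac R2\ge\frac{M-R}2-\frac R2\ge2^{b-1}R.$$
So $\tilde c_{ij}=2^{t-2p}S(t)$ has relative error at most $2^{-b}$.

It remains to carry out one test at all positions simultaneously, each with its own $t=t_{ij}$. The integer $S(t)$ may be very long, so we compute it modulo a prime $Q>2M$. Set
$$x_{ik}=(2^p\bar a_{ik})\,2^{e_{ik}}\bmod Q,\qquad y_{kj}=(2^p\bar b_{kj})\,2^{f_{kj}}\bmod Q,$$
where negative powers of two are modular inverses. Then
$$S(t)\equiv2^{-t}\sum_k[s_k\ge t]\,x_{ik}y_{kj}\pmod Q.$$
For $Q=n^{O(1)}$, one call of Lemma 5.3 gives these residues at all positions. Let $S'$ be the residue of least magnitude. We declare $t$ small, with value $S'$, if $|S'|\le M$.

If $t$ is small, this answer is correct. If it is not, the answer is wrong only when $Q$ divides one of the $2M+1$ nonzero integers $S(t)-z$ with $|z|\le M$. Each of them has $n^{O(1)}$ bits, and hence $n^{O(1)}$ prime factors.

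A run in which every answer is correct makes $O(n^2\log n)$ tests, and these are determined by the input alone. So there is a set of at most $n^{\kappa}$ primes, for a constant $\kappa$, outside which all answers are correct. Increase $\kappa$ if necessary so that $n^\kappa>2M$, and draw $Q$ uniformly from the primes in $[n^{\kappa+3},2n^{\kappa+3}]$. The failure probability is $O(n^{-3}\log n)\le n^{-2}$. ∎

### 5.3 Deciding the Rounding

*Proof of Theorem 5.1.* Apply Lemma 5.4 with $b=p+5$, and let $z_{ij}\in\mathbb F_{p+1}$ be nearest to $\tilde c_{ij}$. Apply the lemma again, in precision $p+1$ and with $b=1$, to
$$\begin{pmatrix}A&-Z\end{pmatrix}\begin{pmatrix}B\\I\end{pmatrix}=C-Z.$$
This determines whether each $c_{ij}-z_{ij}$ is negative, zero or positive. Both calls succeed with probability at least $1-2n^{-2}\ge1-1/n$.

Fix a position. If $\tilde c=0$, then $c=0$. Otherwise let $z^-<z<z^+$ be consecutive elements of $\mathbb F_{p+1}$. Both gaps are at least $2^{-p-1}|z|$, so $\tilde c$ lies between $z^-$ and $z^+$ at distance at least $2^{-p-2}|z|$ from each. Also,
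$$|\tilde c-c|\le2^{-p-5}|c|\le2^{-p-3}|z|.$$
Hence $z^-<c<z^+$, and the sign of $c-z$ tells us which of $(z^-,z)$, $\{z\}$ and $(z,z^+)$ contains $c$. The set $\mathbb F_{p+1}$ contains $\mathbb F_p$ and the midpoints of its gaps, so each rounding mode is constant on each of these three sets. ∎

## 6 Applications

### 6.1 Gaussian Elimination and Triangular Systems

Let $\gamma_k=ku/(1-ku)$, and assume $ku<1$ whenever this symbol is used.

**Theorem 6.1.** *Let $A\in\mathbb F_p^{n\times n}$, with $n$ a power of two. If no pivot is zero, Gaussian elimination with partial pivoting can be carried out in expected time $\tilde O(p\,n^{3-\delta_1})$ so that the permutation $\Pi$ and the computed factors satisfy*
$$|\Pi A-\hat L\hat U|\le\gamma_{1+\log_2n}\,|\hat L||\hat U|.$$
*In the same time, a nonsingular triangular system $TX=B$ with $n$ right-hand sides can be solved so that $|T\hat X-B|\le\gamma_{1+\log_2n}|T||\hat X|$.*

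*Proof.* We use recursive elimination [27]. To factor a panel of columns, factor its left half, solve for the corresponding rows of $U$ in the right half, update the rows below them, and factor the right half. Triangular solves are halved recursively in the same way. Each update calls Algorithm 1 and then performs an ordinary floating-point subtraction. Interchanges are applied to whole rows. They involve only rows that have received updates with the same inner indices, so we may label rows by their final positions.

Entry $(i,j)$ receives $J\le\log_2n$ updates. Their inner index sets $K_1,\dots,K_J$ are the dyadic intervals in the binary decomposition of $\{1,\dots,\min(i,j)-1\}$. By (2), update $t$ computes
$$z_t=\Big(z_{t-1}-\sum_{k\in K_t}\hat l_{ik}\hat u_{kj}(1+\theta_k)\Big)(1+\epsilon_t),\qquad|\theta_k|\le2u,\quad|\epsilon_t|\le u,$$
starting from $z_0=(\Pi A)_{ij}$. At the end, either $\hat u_{ij}=z_J$, or $\hat l_{ij}$ is the rounded quotient $z_J/\hat u_{jj}$.

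Solve the recurrence for $z_0$. A term with $k\in K_t$ is multiplied by $1+\theta_k$ and by $t-1$ factors $(1+\epsilon)^{-1}$. The term with $k=\min(i,j)$ is multiplied by at most $J+1$ such factors. By [17, Lemmas 3.1 and 3.3], each term has relative perturbation at most $\gamma_{J+1}$. This is the stated bound, and the same recurrence applies to a triangular solve.

For each power of two $w$, the updates with inner dimension $w$ form at most $(n/w)^2$ products of $w\times w$ matrices. The total time is $\sum_w(n/w)^2\,\tilde O(p\,w^{3-\delta_1})=\tilde O(p\,n^{3-\delta_1})$. ∎

### 6.2 Entrywise Inversion of M-Matrices

For a matrix $G\ge0$ with zero diagonal and a vector $v\ge0$, let $\mathcal M(G,v)=\operatorname{diag}(G\mathbf 1+v)-G$. We write $X\approx_\eta Y$ if $\exp(-\eta)Y\le X\le\exp(\eta)Y$. We use the subtraction-free recursion of [9], which goes back to the elimination of [16], with Algorithm 1 for its products.

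**Theorem 6.2.** *Suppose that $\mathcal M=\mathcal M(G,v)$ is $n\times n$ and nonsingular, and that the entries of $G$ and $v$ are floating-point numbers of $L$ bits, exponents included. For $0<\epsilon<\frac12$, a matrix $Z\approx_\epsilon\mathcal M^{-1}$ can be computed with an expected $\tilde O(n^{3-\delta_1}(L+\log\frac1\epsilon))$ bit operations.*

*Proof.* By the all minors matrix tree theorem [5], the determinant and cofactors of $\mathcal M$ are polynomials in $G$ and $v$ with nonnegative coefficients and degree at most $n$. Hence
$$(G',v')\approx_\eta(G,v)\implies\mathcal M(G',v')^{-1}\approx_{2n\eta}\mathcal M(G,v)^{-1}.\tag{11}$$
Pad with an identity block so that $n$ is a power of two. Partition into halves, and define
$$Z_1=\mathcal M(G_{11},v_1+G_{12}\mathbf 1)^{-1},\qquad U=Z_1G_{12},\qquad V=G_{21}Z_1.$$
The matrix inverted here is the leading block of $\mathcal M$. Its Schur complement is $\mathcal M(G',v')$, where $G'$ is the off-diagonal part of $G_{22}+G_{21}U$ and $v'=v_2+Vv_1$. The formula for $v'$ follows from $U\mathbf 1=\mathbf 1-Z_1v_1$. Both matrices are nonsingular M-matrices. With $Z_2=\mathcal M(G',v')^{-1}$,
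$$\mathcal M^{-1}=\begin{pmatrix}Z_1+UZ_2V&UZ_2\\Z_2V&Z_2\end{pmatrix}.$$

Compute $Z_1$ and $Z_2$ recursively. All operands are nonnegative, so by (2) each product, sum and scalar reciprocal is accurate to $\approx_\eta$ with $\eta=3u$. Let $E(n)$ bound the error of the whole procedure in this sense. By (11), the computed $Z_1$ and $Z_2$ have errors at most
$$E_1=E(n/2)+2n\eta,\qquad E_2=E(n/2)+n(E_1+3\eta).$$
The assembled inverse has error at most $2E_1+E_2+5\eta$. Thus
$$E(n)\le(n+3)E(n/2)+O(n^2\eta),\qquad E(1)=\eta,$$
which gives $E(n)\le n^{O(\log n)}u$. It suffices to take $p=L+\lceil\log_2\frac1\epsilon\rceil+O(\log^2n)$.

The polynomial formulas also show that each level of recursion increases the magnitude of the exponents by at most a factor $n^{O(1)}$. So all exponents have $O(L+\log^2n)$ bits. Each call makes two recursive calls and $O(1)$ products, and Theorem 4.1 gives the stated cost. ∎

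### 6.3 Convolution

**Corollary 6.3.** *The convolution of two sequences of $N$ numbers in $\mathbb F_p$ can be computed in expected time $\tilde O(pN^{2-\delta_1/2})$, with error at most $2u\sum_k|a_kb_{r-k}|$ in entry $r$. If significands and exponents have $O(\log N)$ bits, it can be correctly rounded, with high probability, in expected time $\tilde O(N^{2-\delta_2/2})$.*

*Proof.* As in [3], we arrange the convolution as a matrix product. Let $n=\lceil\sqrt{2N}\rceil$, and extend both sequences, indexed from 0, by zeros. For $0\le i,j<n$,
$$c_{in+j}=\sum_{-N<k<n}a_{in+k}\,b_{j-k}.$$
This product has inner dimension $m=O(N)$ and the same nonzero terms as the convolution. Apply Theorems 4.1 and 5.1. ∎

### 6.4 How Small Can the Exponent Be?

An encoding due to Yuval [29] shows that grade A is at least as hard as the $(\max,+)$ product. Given integer matrices $(e_{ik})$ and $(f_{kj})$, choose an integer $\lambda$ with $2^\lambda\ge4m$, and set $a_{ik}=2^{\lambda e_{ik}}$ and $b_{kj}=2^{\lambda f_{kj}}$. If $s=\max_k(e_{ik}+f_{kj})$, then any approximation of $c_{ij}$ with relative error at most $\frac12$ lies in
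$$\big[2^{\lambda s-1},\,2^{\lambda(s+1)-1}\big),$$
and so determines $s$. The exponent of grade A multiplication therefore cannot fall below that of APSP with polynomially bounded integer weights.

## 7 Conclusions and Future Work

We have shown that componentwise accuracy does not require cubic time. A grade B product suffices once the terms are grouped and scaled so that its rank-one error bound is below the error allowed in each entry. For formats of logarithmic length, even correct rounding takes subcubic time. The savings are small, and they appear only at dimensions far beyond practical use, so we report no experiments.

Several questions remain. We do not know whether correct rounding can be done deterministically in subcubic time, or with an operation count that is independent of the exponent range. We also do not know whether grade A multiplication has exactly the same exponent as the $(\min,+)$ product. Finally, the scaling (7) can be used with any fixed-point GEMM. It may be of practical use for inputs that need only a few pivots and groups.

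## 8 AI Usage Disclosure

This paper was written by an AI model, Claude. Its proofs have not been independently reviewed or formally verified.
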